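# Comparison for Non-Convex Hamilton-Jacobi Equations with Arbitrary Borel Discontinuities

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove strong comparison, existence and uniqueness for the coercive equations $u+H(x,Du)=0$ and $u_t+H(x,Du)=0$ when $H$ is only Borel measurable in $x$ and has no convexity in $p$. No assumption is made on the set of discontinuities, and junction conditions may be imposed on any Borel set. Solutions are defined as by Ishii, but with Lipschitz test-functions. The main step is a regularization of subsolutions in which an infinite game replaces the sup-convolution. It relies on Martin's Borel determinacy theorem, and we show that this cannot be avoided: the comparison result implies Borel determinacy.*

**AMS Class. No:** 35F21, 49L25, 35B51, 03E60.

## Introduction

### Three ways of recovering uniqueness

Ishii [I1] extended the viscosity solutions of Crandall and Lions [CL] to discontinuous Hamiltonians by using the envelopes $H_*$ and $H^*$. His notion gives existence and stability, but not uniqueness. Already for two convex Hamiltonians separated by a hyperplane, the minimal and maximal solutions $\mathbf U^-$ and $\mathbf U^+$ may differ [BBC]. Uniqueness has since been recovered along three lines.

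*Metric methods.* Newcomb and Su [NS], Camilli and Siconolfi [CS], Briani and Davini [BD], and Liu, Shanmugalingam and Zhou [LSZ] allow very rough dependence in $x$. They rely on an optical distance, hence on quasi-convexity in $p$. See also [GH] for discontinuous source terms and [LW] for Perron's method in metric spaces.

*Stratifications.* Bressan and Hong [BH] and Barles and Chasseigne [BC] treat discontinuities of any codimension. They need convexity, a stratification of the discontinuities, and continuity along the strata.

*Junctions.* Imbert and Monneau [IM] and Lions and Souganidis [LS] use piecewise $C^1$ test-functions. Convexity can then be dropped [LS, FIM, FM], but the interface has codimension one.

In its closing pages, the book [BC] asks whether its geometric restrictions are necessary, how to work with $\mathbf U^+$ beyond codimension one, and whether a pure pde approach can reach non-convex equations. It also outlines a formal proof: enlarge the space of test-functions, then regularize the subsolution until it belongs to that space. The right space and the regularization are both left open.

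Smooth test-functions cannot suffice, even if the envelopes are removed from the definition. For $u+|u'|=\mathbf 1_{\{x\neq0\}}$ on $(-1,1)$, the functions $\frac12+\frac14|x|$ and $1-e^{-|x|}$ are a sub and a supersolution in that sense, and their difference is larger at $0$ than at $\pm1$. As far as we can see, this also contradicts the comparison principle stated in the preprint [O].

### What we prove

We carry out the formal proof of [BC] for coercive, time-independent Hamiltonians, with neither convexity nor geometry. The test-functions are all Lipschitz functions. To evaluate $H$ on such a function $w$, we freeze the point:
$$\mathbb H[w](x)=\limsup_{t\downarrow0}\frac{w(x)-S_tw(x)}{t},$$
where $S_t$ is the classical semigroup of the $x$-independent Hamiltonian $H(x,\cdot)$. Only three properties of $\mathbb H$ are used: monotonicity, coercivity and Borel measurability. The results therefore cover junction conditions and networks as well.

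1. Strong comparison, existence and uniqueness hold for the stationary and the evolution equation (Theorems 3.1 and 3.3).
2. Conversely, every coercive, order-preserving semigroup with finite speed of propagation solves an equation of this class (Proposition 3.4).
3. The solution is $\mathbf U^+$ if $H$ is lower semicontinuous, and $\mathbf U^-$ if $H$ is upper semicontinuous (Theorem 4.2). For two ordered phases separated by an arbitrary Borel set, it is determined by classical Ishii solutions alone (Theorem 4.4).
4. The comparison result implies Borel determinacy, already for one fixed Hamiltonian in $\mathbb R^2$ with a source term taking the values $0$ and $1$ (Theorem 5.1). It fails for some Lebesgue measurable source terms.

### The key idea

Comparison is easy if the subsolution satisfies its inequality at *every* point, as in the theory of Monge solutions [NS, BD]. We show that every viscosity subsolution is a locally uniform limit of functions which do so, up to a vanishing error (Theorem 2.1).

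To this end, one player reveals a Lipschitz function with increasing precision, while the other reveals a point. The first player wins if the inequality holds for the limit function at the limit point. A winning strategy of the first player can be glued into the regularized subsolution. A winning strategy of the second would produce a test-function violating the viscosity inequality.

The gluing uses a penalization of Borwein–Preiss type [BP]. Turning a strategy of the second player into a dual object is inspired by Martin's treatment of Blackwell games [M2]. Infinite games were applied to the eikonal equation, for another purpose, by Deville and Matheron [DM].

## 1. Hamiltonian Operators and Their Solutions

### 1.1 Basic assumptions

Throughout, $(X,d)$ is a geodesic metric space whose closed balls are compact, for example $\mathbb R^N$, a torus or a finite network. We write $\mathrm{Lip}$ for the Lipschitz functions on $X$, bounded or not. The set $\mathrm{Lip}_K$ of $K$-Lipschitz functions carries the topology of locally uniform convergence. The descending slope
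$$|D^-w|(x)=\limsup_{y\to x}\frac{(w(x)-w(y))_+}{d(x,y)}$$
is subadditive in $w$ and vanishes at local minimum points.

A *Hamiltonian operator* is a map $(x,w)\in X\times\mathrm{Lip}\mapsto\mathbb H[w](x)\in\mathbb R$ satisfying, for some $L,\nu,M>0$:

**(Mon)** — *Monotonicity.* $\ \mathbb H[w](x)-\mathbb H[w'](x)\le L\,|D^-(w-w')|(x)$.

**(Coer)** — *Coercivity.* $\ \mathbb H[w](x)\ge\nu|D^-w|(x)-M$ and $\mathbb H[0](x)\le M$.

We call it *Borel* if, in addition:

**(Bor)** — *Measurability.* For each $K$, the map $(x,w)\mapsto\mathbb H[w](x)$ is Borel on $X\times\mathrm{Lip}_K$.

By (Mon), $\mathbb H$ is local and unaffected by the addition of constants. Moreover,
$$\mathbb H[w](x)\le\mathbb H[w'](x)\quad\text{if }w-w'\text{ has a local minimum at }x,\tag{1.1}$$
$$|\mathbb H[w+\psi]-\mathbb H[w]|\le L\,\mathrm{Lip}(\psi).\tag{1.2}$$

### 1.2 Definition and first properties

We consider the equation
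$$u+\mathbb H[u]=0\quad\text{in }X.\tag{E}$$
Discount factors and source terms are included. Indeed, if $\mathbb H$ is a Borel Hamiltonian operator, so is $\lambda\mathbb H-g$ for $\lambda>0$ and $g$ bounded and Borel.

We write $\mathbb H_*[\phi]$ and $\mathbb H^*[\phi]$ for the l.s.c. and u.s.c. envelopes of the function $y\mapsto\mathbb H[\phi](y)$.

**Definition 1.1** — *Sub and supersolutions.* A bounded u.s.c. function $u$ is a *subsolution* of (E) if, for every $\phi\in\mathrm{Lip}$ and at every local maximum point $x$ of $u-\phi$,
$$u(x)+\mathbb H_*[\phi](x)\le0.$$
A bounded l.s.c. function $v$ is a *supersolution* if, for every $\phi\in\mathrm{Lip}$ and at every local minimum point $x$ of $v-\phi$,
$$v(x)+\mathbb H^*[\phi](x)\ge0.$$
A *solution* is both a sub and a supersolution. A bounded Lipschitz function $w$ is a *pointwise* subsolution [resp. supersolution] if $w+\mathbb H[w]\le0$ [resp. $\ge0$] at every point.

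By (1.1), pointwise subsolutions are subsolutions, and the maximum of two pointwise subsolutions is again one. The symmetric statements hold for supersolutions. The next two lemmas do not use (Bor).

**Lemma 1.2.**

*(i) Every subsolution $u$ is Lipschitz continuous.*

*(ii) Let $v$ be a supersolution, and let $w\in\mathrm{Lip}$ satisfy $w+\mathbb H[w]\le\gamma$ at every point of $B(\bar x,R)$. If $\alpha R$ exceeds the oscillation of $v-w$ on $\overline B(\bar x,R)$, then $w(\bar x)\le v(\bar x)+\gamma+L\alpha$.*

*Proof —* (i) Let $\nu K>M+\|u\|_\infty$, $y\in X$ and $\phi=Kd(\cdot,y)$. Since $X$ is geodesic, $|D^-\phi|=K$ outside $y$. By (Coer), the maximum of $u-\phi$ can only be attained at $y$. Hence $u\le u(y)+Kd(\cdot,y)$.

(ii) The minimum of $v-w+\alpha d(\cdot,\bar x)$ over the closed ball is attained at a point $x$ of the open ball. Testing $v$ with $w-\alpha d(\cdot,\bar x)$ and using (1.2), we get $v(x)-w(x)\ge-\gamma-L\alpha$. Finally, $(v-w)(\bar x)\ge(v-w)(x)$. **Q.E.D.**

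Let $\underline u$ be the supremum of all pointwise subsolutions, and $\overline u$ the infimum of all pointwise supersolutions. The following lemma is Ishii's bump argument [I2].

**Lemma 1.3** — *Perron envelopes. We have $-M\le\underline u\le\overline u\le M$. Moreover, $\underline u$ is a supersolution and $\overline u$ is a subsolution.*

*Proof —* The constants $-M$ and $M$ are a pointwise sub and supersolution. Lemma 1.2(ii), with $R\to\infty$ and then $\alpha\to0$, gives $\underline u\le\overline u$.

The function $\underline u$ is l.s.c. Assume that $\underline u-\phi$ has a local minimum, equal to $0$, at $x$, and that $\phi(x)+\mathbb H^*[\phi](x)<0$. For small $\delta,\rho>0$, the function $\phi'=\phi+\delta(\rho-d(\cdot,x))$ satisfies $\phi'+\mathbb H[\phi']\le0$ in $B(x,3\rho)$. It also satisfies $\phi'<\underline u$ on the compact set $\{2\rho\le d(\cdot,x)\le3\rho\}$.

By compactness, some pointwise subsolution $w$ exceeds $\phi'$ on this set. The function equal to $\max(w,\phi')$ in $B(x,3\rho)$ and to $w$ elsewhere is a pointwise subsolution. It exceeds $\underline u$ at $x$, a contradiction. The proof for $\overline u$ is symmetric. **Q.E.D.**

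### 1.3 Examples

**Example 1.4** — *Borel Hamiltonians.* Let $X=\mathbb R^N$ and assume:

**(H$_{\rm BA}$)** — $H(x,p)$ is Borel in $x$, and
$$|H(x,p)-H(x,q)|\le L|p-q|,\qquad H(x,p)\ge\nu|p|-M,\qquad H(x,0)\le M.$$

Fix $x$ and set $h=H(x,\cdot)$. Let $S_tw$ be the viscosity solution of $W_t+h(DW)=0$ with initial data $w$, and define
$$\mathbb H[w](x)=\limsup_{t\downarrow0}\frac{w(x)-S_tw(x)}t.\tag{1.3}$$
We call $\mathbb H$ the *frozen operator* of $H$. The classical comparison result in cones of slope $L$ (see [Ba]) and the Oleinik-Lax formula give
$$S_tw(x)-S_tw'(x)\le\max_{\overline B(x,Lt)}(w-w'),\tag{1.4}$$
$$S_tw(x)\le\min_{\overline B(x,\nu t)}w+Mt,\qquad S_t0\ge-Mt.\tag{1.5}$$

By (1.4), the difference of the quotients in (1.3) for $w$ and $w'$ is at most
$$t^{-1}\Big[(w-w')(x)-\min_{\overline B(x,Lt)}(w-w')\Big],$$
whose upper limit is $L|D^-(w-w')|(x)$. This is (Mon), and (1.5) gives (Coer) in the same way.

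The value $S_tw(x)$ depends continuously on $t$, $x$, $w\in\mathrm{Lip}_K$ and the restriction of $h$ to $\{|p|\le K\}$. This restriction is a Borel function of $x$, and the upper limit may be taken along rational $t$. Hence (Bor) holds.

If $w$ is differentiable at $x$, then (Mon) gives $\mathbb H[w](x)=H(x,Dw(x))$. *For $C^1$ test-functions, Definition 1.1 is therefore exactly Ishii's definition.* Note also that $\mathbb H$ is non-decreasing in $H$.

**Example 1.5** — *Junction conditions.* The three assumptions are stable under maxima, minima, and patching along a Borel set $\Gamma$.

A condition on $\Gamma$ is usually given only for model functions. Let $(\phi_j)$ be a countable family in $\mathrm{Lip}$ containing $0$. Let $F_j$ be Borel functions on $\Gamma$ such that $\phi_j\mapsto F_j$ satisfies (Mon) and (Coer) with $L\ge\nu$. By subadditivity of the slope,
$$\mathbb H[w](x)=\inf_j\big\{F_j(x)+L|D^-(w-\phi_j)|(x)\big\}$$
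extends this assignment and satisfies all three assumptions on $\Gamma$. No geometry is involved.

For instance, take $\Gamma=\{x_N=0\}$ and the models $p'\cdot x'+p_1(x_N)_++p_2(x_N)_-$ with rational coefficients. We may use any junction function $F(x,p',p_1,p_2)$ which is Borel in $x$, bounded at $p=0$, uniformly Lipschitz in $p$, non-increasing in $p_1$ and $p_2$, and bounded below by $\nu(|p'|+(p_1)_-+(p_2)_-)-M$.

Suppose that $F$ and the Hamiltonians $H_1,H_2$ on the two sides are continuous. For piecewise $C^1$ test-functions, $\mathbb H_*$ and $\mathbb H^*$ then reduce on $\Gamma$ to $\min(H_1,H_2,F)$ and $\max(H_1,H_2,F)$. Our solution is thus a junction viscosity solution in the sense of [BC], and it coincides with that solution whenever the latter is unique.

## 2. Regularization of Subsolutions

In this section $\mathbb H$ is a Borel Hamiltonian operator.

**Theorem 2.1** — *Regularization. Let $u$ be a subsolution of (E), $Q=\overline B(\bar x,R)$ and $0<\eta<1$. There exists $\tilde u\in\mathrm{Lip}$ such that, at every point of $Q$,*
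$$u-2\eta\le\tilde u\le u,\qquad\tilde u+\mathbb H[\tilde u]\le L\eta.$$

We use the following result ([M1], see also [K, Theorem 20.5]).

**Martin's theorem.** *Two players alternately choose moves from finite non-empty sets, which may depend on the previous moves. The infinite plays form a compact metric space for the product topology. If the set of plays won by the first player is Borel, and the second player wins all other plays, then one of them has a winning strategy.*

### 2.1 The game

By Lemma 1.2, $u$ is Lipschitz. Fix $K\ge\mathrm{Lip}(u)+1$ with $\nu K>M+\|u\|_\infty+1$, and set
$$\mathcal W=\big\{w\in\mathrm{Lip}_K:\ u-1\le w\le u,\ \ w=u\text{ outside }B(\bar x,R+1)\big\}.$$
This set is compact for the sup norm $\|\cdot\|$. For $n\ge0$, let
$$r_n=2^{-n},\qquad\varepsilon_n=\tfrac18\eta\,4^{-n}.$$
For $n\ge1$, fix a finite $\varepsilon_n$-net $\mathcal W_n\subset\mathcal W$ and a finite $r_n$-net $Q_n\subset Q$. Set $w_0=u$. In round $n\ge1$:

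- Player I chooses $w_n\in\mathcal W_n$ with $\|w_n-w_{n-1}\|\le3\varepsilon_{n-1}$.
- Player II then chooses $x_n\in Q_n$, with $d(x_n,x_{n-1})\le4r_{n-1}$ if $n\ge2$.

Legal moves always exist. Each play $b$ has an *outcome* $(w_b,x_b)=\lim(w_n,x_n)\in\mathcal W\times Q$, and
$$\|w_b-w_n\|\le4\varepsilon_n\quad(n\ge0),\qquad d(x_b,x_n)\le8r_n\quad(n\ge1).\tag{2.1}$$
Player I wins if
$$w_b(x_b)+\mathbb H[w_b](x_b)\le0.$$
The outcome depends continuously on $b$. By (Bor), Martin's theorem applies.

### 2.2 Gluing a strategy of Player I

The next lemma uses only the rules for Player II. We state it in a form which will serve again in Section 4.

**Lemma 2.2** — *Gluing. Let $\sigma$ be a strategy of Player I. To each play $b$ following $\sigma$, associate a function $w_b\in\mathrm{Lip}_K$. Assume that $|w_b-w_{b'}|\le8\varepsilon_n$ on $Q$ whenever $b$ and $b'$ agree up to and including the move $w_n$.*

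*Then there exists $\tilde u\in\mathrm{Lip}$ with the following property. For each $y\in Q$, there is a play $b$ following $\sigma$ such that $d(y,x_n)\le3r_n$ for all $n\ge1$, and*
$$w_b(y)-\eta\le\tilde u(y)\le w_b(y),\qquad\mathbb H[\tilde u](y)\le\mathbb H[w_b](y)+L\eta.$$

*Proof —* For a play $b$ following $\sigma$, the function
$$\psi_b=\eta\sum_{n\ge1}r_n\,d(\cdot,x_n)$$
is non-negative and $\eta$-Lipschitz. We set $\tilde u=\sup_b(w_b-\psi_b)$, which is $(K+\eta)$-Lipschitz. Fix $y\in Q$. The map $b\mapsto w_b(y)-\psi_b(y)$ is continuous on a compact set, so the supremum is attained at some $b$.

Assume that $d(y,x_n)>3r_n$ for some $n$, and take the first such $n$. Let $b'$ be the play following $\sigma$ which agrees with $b$ up to $w_n$, and in which Player II then chooses points $x'_k$ with $d(y,x_k')\le r_k$ for all $k\ge n$. These moves are legal, since $d(x'_n,x_{n-1})\le r_n+3r_{n-1}$ if $n\ge2$, and $d(x'_{k+1},x'_k)\le2r_k$. We have
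$$\psi_b(y)-\psi_{b'}(y)\ge3\eta r_n^2-\eta\sum_{k\ge n}r_k^2=\tfrac53\eta\,4^{-n}>8\varepsilon_n\ge w_b(y)-w_{b'}(y).$$
This contradicts the maximality of $b$.

Hence $d(y,x_n)\le3r_n$ for all $n$, and $\psi_b(y)\le3\eta\sum_{n\ge1}4^{-n}=\eta$. Finally, $\tilde u-(w_b-\psi_b)$ has a minimum at $y$, so (1.1) and (1.2) give the last inequality. **Q.E.D.**

### 2.3 Turning a strategy of Player II into a test-function

**Lemma 2.3** — *Lowering. Let $\tau$ be any strategy of Player II. There exists $\beta\in\mathcal W$, $\beta\ne u$, with the following property. For each $y$ such that $\beta(y)<u(y)$, there is a play following $\tau$ whose outcome $(w,x)$ satisfies*
$$\beta\le w\ \text{ on }X,\qquad\beta(y)\ge w(x)+Kd(x,y).\tag{2.2}$$

*Proof —* We repeatedly lower $u$ at the points indicated by $\tau$. A *position of length $n$* is a legal sequence $s=(w_1,x_1,\dots,w_n,x_n)$ following $\tau$. The empty position has length $0$.

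**(a)** *A claim at finite depth.* Fix $m\ge1$. Let $s$ be a position of length $n\le m$, and let $f\in\mathcal W$ satisfy $\|f-w_n\|\le\varepsilon_n$. We claim that there exists $f'\in\mathcal W$ such that:

1. $f'\le f$ and $\varepsilon_n\le\|f-f'\|\le2\varepsilon_n$.
2. For each $y$ with $f'(y)<f(y)$, there is a position of length $m$ whose last moves $(\hat w,\hat x)$ satisfy
$$f'\le\hat w+\varepsilon_m\ \text{ on }X,\qquad f'(y)\ge\hat w(\hat x)-2\varepsilon_m+Kd(\hat x,y).$$

We argue by backward induction on $n$.

**(b)** *The case $n=m$.* Set
$$c=f(x_m)-\varepsilon_m+Kd(x_m,\cdot),\qquad f'=\min(f,c).$$
Since $f$ is $K$-Lipschitz, $c\ge f-\varepsilon_m$, with equality at $x_m$. This gives Property 1. Property 2 holds with the position $s$ itself.

It remains to check that $f'\in\mathcal W$. We have
$$c\ge w_m-2\varepsilon_m\ge u-4\varepsilon_0-2\varepsilon_m\ge u-1.$$
If $y\notin B(\bar x,R+1)$, then $d(x_m,y)\ge1$. Therefore $c(y)\ge u(x_m)+(K-1)d(x_m,y)\ge u(y)$, and $f'(y)=u(y)$.

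**(c)** *From $n+1$ to $n$.* Set $f_0=f$. As long as $\|f-f_k\|<\varepsilon_n$, we define $f_{k+1}$ as follows. Choose $w_{n+1}\in\mathcal W_{n+1}$ with $\|w_{n+1}-f_k\|\le\varepsilon_{n+1}$. This move is legal after $s$, because
$$\|w_{n+1}-w_n\|\le\varepsilon_{n+1}+2\varepsilon_n\le3\varepsilon_n.$$
Together with the reply of $\tau$, it extends $s$ to a position of length $n+1$. Let $f_{k+1}$ be given by the induction hypothesis, applied to this position and to $f_k$.

The sequence $(f_k)$ is non-increasing, and two consecutive terms are at distance at least $\varepsilon_{n+1}$. So any two distinct terms are at distance at least $\varepsilon_{n+1}$. Since $\mathcal W$ is compact, the procedure stops. Let $f'$ be its last term. Then
$$\varepsilon_n\le\|f-f'\|\le\varepsilon_n+2\varepsilon_{n+1}\le2\varepsilon_n.$$

If $f'(y)<f(y)$, let $k$ be the last index such that $f_{k+1}(y)<f_k(y)$. Then $f'\le f_{k+1}$ and $f'(y)=f_{k+1}(y)$. Hence Property 2 at $y$ passes from $f_{k+1}$ to $f'$, and the claim is proved.

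**(d)** *Passing to the limit.* Let $\beta_m$ be given by the claim for the empty position and $f=u$. Along a subsequence, $\beta_m\to\beta\in\mathcal W$, and $\|u-\beta\|\ge\varepsilon_0$.

Let $\beta(y)<u(y)$. For large $m$ in the subsequence, Property 2 provides a position $s_m$ of length $m$, with last moves $(\hat w_m,\hat x_m)$. There are finitely many positions of each length. By a diagonal extraction, we may therefore assume that, for each $n$, the first $n$ rounds of $s_m$ are eventually independent of $m$.

These rounds define a play following $\tau$. The rules of the game imply that $(\hat w_m,\hat x_m)$ converges to its outcome $(w,x)$. Letting $m\to\infty$ in Property 2 gives (2.2). **Q.E.D.**

### 2.4 Proof of Theorem 2.1

**(a)** *Player II has no winning strategy.* Assume that $\tau$ is one, and let $\beta$ be given by Lemma 2.3. We claim that
$$\beta+\mathbb H[\beta]>0\quad\text{at every point of the open set }\{\beta<u\}.\tag{2.3}$$
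Let $y$ belong to this set, and let $(w,x)$ be as in (2.2).

If $x=y$, then $w-\beta$ has a minimum, equal to $0$, at $y$. The play is won by Player II, so (1.1) gives
$$\beta(y)+\mathbb H[\beta](y)\ge w(y)+\mathbb H[w](y)>0.$$

If $x\ne y$, then $\beta(y)\ge\beta(x)+Kd(x,y)$. For $z$ on a geodesic from $x$ to $y$, we get
$$\beta(z)\le\beta(x)+Kd(x,z)\le\beta(y)-Kd(z,y).$$
Hence $|D^-\beta|(y)\ge K$. By (Coer) and the choice of $K$, (2.3) holds in this case too.

The function $u-\beta$ has compact support, so it attains a positive maximum at some $\hat y$. By (2.3),
$$\mathbb H_*[\beta](\hat y)\ge-\beta(\hat y)>-u(\hat y).$$
This is impossible, since $u$ is a subsolution.

**(b)** *Conclusion.* By Martin's theorem, Player I has a winning strategy $\sigma$. By (2.1), Lemma 2.2 applies to the outcomes $w_b$. For $y\in Q$, the play $b$ it provides has $x_b=y$ and is won by Player I. Therefore
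$$\tilde u(y)+\mathbb H[\tilde u](y)\le w_b(y)+\mathbb H[w_b](y)+L\eta\le L\eta.$$
Since $u-\eta/2\le w_b\le u$, we also have $u-2\eta\le\tilde u\le u$ on $Q$. **Q.E.D.**

## 3. Comparison Results

### 3.1 The stationary case

**Theorem 3.1** — *Strong comparison. Let $\mathbb H$ be a Borel Hamiltonian operator, for instance the frozen operator of any $H$ satisfying* (H$_{\rm BA}$)*. If $u$ is a subsolution and $v$ a supersolution of (E), then $u\le v$ in $X$.*

*Equation (E) has a unique solution. It is Lipschitz continuous and equal to both $\underline u$ and $\overline u$.*

*Proof —* Fix $\bar x\in X$ and $0<\eta<1$. Choose $R$ with $\eta R>2(\|u\|_\infty+\|v\|_\infty+1)$, and let $\tilde u$ be given by Theorem 2.1. Lemma 1.2(ii), with $\alpha=\eta$ and $\gamma=L\eta$, gives
$$u(\bar x)-2\eta\le\tilde u(\bar x)\le v(\bar x)+2L\eta.$$
Letting $\eta\to0$, we obtain $u\le v$.

By Lemma 1.3, this applies to the subsolution $\overline u$ and the supersolution $\underline u$. Hence $\overline u\le\underline u\le\overline u$, and the common value is a solution. **Q.E.D.**

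**Remark 3.2** — *Stability.* Let $u_k$ be the solutions for Borel Hamiltonian operators $\mathbb H_k$ with common constants. Assume that, for each $\phi\in\mathrm{Lip}$, the half-relaxed limits of $\mathbb H_k[\phi]$ lie between $\mathbb H_*[\phi]$ and $\mathbb H^*[\phi]$. Then $u_k$ converges locally uniformly to the solution of (E). The usual half-relaxed limits argument [Ba] applies, because adding $\pm\delta d(\cdot,x)$ to a test-function makes an extremum strict at a cost $L\delta$.

### 3.2 The evolution case

We now consider
$$u_t+\mathbb H[u]=0\quad\text{in }X\times(0,+\infty).\tag{E-evol}$$
All functions are defined on $X\times[0,+\infty)$ and bounded on each strip $X\times[0,T]$. The test-functions are $\phi(x)+\psi(t)$, with $\phi\in\mathrm{Lip}$ and $\psi\in C^1$.

An u.s.c. function $u$ is a subsolution if $\psi'(t)+\mathbb H_*[\phi](x)\le0$ at the local maximum points of $u-\phi-\psi$ with $t>0$. Supersolutions are defined symmetrically, with $\mathbb H^*$.

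**Theorem 3.3** — *Strong comparison, evolution case. Let $\mathbb H$ be a Borel Hamiltonian operator, and let $u_0$ be bounded and uniformly continuous. If $u$ is a subsolution and $v$ a supersolution of (E-evol) with $u(\cdot,0)\le u_0\le v(\cdot,0)$, then $u\le v$. There is a unique continuous solution with initial data $u_0$.*

*Proof —* We reduce to the stationary case by an implicit time discretization, in the spirit of [CLi]. For the comparison, we may assume that $u_0$ is Lipschitz, by uniform approximation and addition of constants. Fix $T>0$.

**(a)** *Behavior at $t=0$.* Let $C=M+L(\mathrm{Lip}(u_0)+1)$. For $0<\alpha\le1$ and $y\in X$, we have $|\mathbb H[u_0\pm\alpha d(\cdot,y)]|\le C$. Hence the function
$$u-u_0-\alpha d(\cdot,y)-Ct-\frac{\alpha}{T-t}$$
attains its maximum over $X\times[0,T)$ at $t=0$. Letting $\alpha\to0$ gives $u\le u_0+Ct$. In the same way, $v\ge u_0-Ct$.

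**(b)** *Regularization in time.* Let $B>0$ bound $|u|$ and $|v|$ on $X\times[0,T]$, and let $\delta=3\sqrt{B\varepsilon}$ with $\varepsilon$ small. For $s\in[\delta,T-\delta]$, set
$$U(x,s)=\max_{t\in[0,T]}\Big\{u(x,t)-\frac{(t-s)^2}{2\varepsilon}\Big\},\qquad V(x,s)=\min_{t\in[0,T]}\Big\{v(x,t)+\frac{(t-s)^2}{2\varepsilon}\Big\}.$$
These functions are respectively u.s.c. and l.s.c., and the optimal times satisfy $|t-s|<\delta$. Put $m(s)=\sup_X(U-V)(\cdot,s)$. By (a), $m(\delta)\le4C\delta$.

If $U(\cdot,s)-\phi$ has a local maximum at $x$, with optimal time $t$, then
$$\frac{t-s}\varepsilon+\mathbb H_*[\phi](x)\le0.\tag{3.1}$$
In particular, $U(\cdot,s)$ is a subsolution of (E) for the operator $\mathbb H-B-\delta/\varepsilon$. It is therefore Lipschitz.

**(c)** *One time step.* Let $\delta\le s-\lambda<s$, and set $g=U(\cdot,s-\lambda)$ and $c=\lambda^2/(2\varepsilon)$. Using the same $t$ in the definition of $g(x)$, we get
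$$U(x,s)-g(x)\le\lambda\frac{t-s}\varepsilon+c.$$
With (3.1), this shows that $U(\cdot,s)-c$ is a subsolution of $w+\lambda\mathbb H[w]-g=0$.

Symmetrically, at a local minimum point $x$ of $V(\cdot,s)-\phi$,
$$V(x,s)+\lambda\mathbb H^*[\phi](x)\ge V(x,s-\lambda)-c\ge g(x)-m(s-\lambda)-c.$$
So $V(\cdot,s)+m(s-\lambda)+c$ is a supersolution of the same equation. Theorem 3.1 gives
$$m(s)\le m(s-\lambda)+\lambda^2/\varepsilon.$$
Subdividing $[\delta,s]$ with $\lambda\to0$, we obtain $m(s)\le m(\delta)\le4C\delta$. Since $u-v\le U-V$, the comparison follows as $\varepsilon\to0$.

**(d)** *Existence.* Let $\underline u$ be the supremum of the continuous subsolutions which are below $u_0$ at $t=0$. Let $\overline u$ be the infimum of the continuous supersolutions which are above $u_0$ at $t=0$. By comparison, $\underline u\le\overline u$. The barriers $w_0\pm Ct$, with $w_0$ a Lipschitz approximation of $u_0$ and $C=C(w_0)$, show that both functions equal $u_0$ at $t=0$.

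We repeat the bump argument of Lemma 1.3 at a point $(x,t)$, with $d(y,x)+(s-t)^2$ in place of $d(y,x)$. The bump has separated variables, so it is a subsolution by (1.1). We find that $\underline u$ is a supersolution and $\overline u$ a subsolution. By comparison, $\underline u=\overline u$. **Q.E.D.**

### 3.3 A converse

The next result shows that the framework contains every reasonable way of solving a coercive, time-independent equation. Characterizations of this type go back to [AGLM]; see [Ca] for a one-dimensional junction.

**Proposition 3.4.** *Let $(S_t)_{t\ge0}$ be a semigroup of maps from $C(X)$ to itself satisfying (1.4) and (1.5), such that $S_tw(x)$ is continuous in $(x,t)$. Then (1.3) defines a Borel Hamiltonian operator. For $u_0$ bounded and uniformly continuous, $u(x,t)=S_tu_0(x)$ is the unique solution of (E-evol) with initial data $u_0$.*

*Proof —* The three assumptions are checked as in Example 1.4, and $|u|\le\|u_0\|_\infty+Mt$. Let $u-\phi-\psi$ have a local maximum, equal to $0$, at $(x,t)$. For small $\lambda>0$, (1.4) gives
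$$\phi(x)+\psi(t)=S_\lambda[u(\cdot,t-\lambda)](x)\le S_\lambda\phi(x)+\psi(t-\lambda).$$
Hence $\psi'(t)+\mathbb H[\phi](x)\le0$. At a minimum point the inequalities are reversed. We conclude by Theorem 3.3. **Q.E.D.**

## 4. Connections with Ishii Solutions

Here $X=\mathbb R^N$, $H$ satisfies (H$_{\rm BA}$), $\mathbb H$ is its frozen operator, and $u_H$ is the solution of (E). Ishii sub and supersolutions refer to $u+H(x,Du)=0$ and are assumed bounded. By Example 1.4, $u_H$ is an Ishii solution. Since $u_H=\underline u$, it is non-increasing in $H$.

### 4.1 Semicontinuous Hamiltonians

**Lemma 4.1.** *Let $w\in\mathrm{Lip}$. If $H$ is l.s.c. and $w$ is an Ishii subsolution near $x$, then $w(x)+\mathbb H[w](x)\le0$. If $H$ is u.s.c. and $w$ is an Ishii supersolution near $x$, then $w(x)+\mathbb H[w](x)\ge0$.*

*Proof —* Let $h=H(x,\cdot)$ and $\varepsilon>0$. In the first case, semicontinuity and the Lipschitz bound in $p$ give $H(y,p)\ge h(p)-\varepsilon$ for $y$ near $x$ and $|p|\le\mathrm{Lip}(w)$.

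Thus $w(y)+t(w(x)-2\varepsilon)$ is a viscosity subsolution of $W_t+h(DW)=0$ for $y$ near $x$. By comparison in cones,
$$w(x)+t(w(x)-2\varepsilon)\le S_tw(x)\quad\text{for small }t.$$
We let $t\to0$ and then $\varepsilon\to0$. The second case is symmetric. **Q.E.D.**

**Theorem 4.2** — *Extremal Ishii solutions. The maximal Ishii subsolution is $\mathbf U^+=u_{H_*}$, and the minimal Ishii supersolution is $\mathbf U^-=u_{H^*}$. In particular, $u_H$ is the classical viscosity solution if $H$ is continuous.*

*Proof —* The envelopes $H_*$ and $H^*$ satisfy (H$_{\rm BA}$). The function $u_{H_*}$ is an Ishii subsolution for $H$, and $u_{H^*}$ is an Ishii supersolution for $H$.

By coercivity, any Ishii subsolution is Lipschitz. By Lemma 4.1, it is a pointwise subsolution for $H_*$, hence it lies below $u_{H_*}$.

Let $v$ be an Ishii supersolution. Take $\nu K>M+\|v\|_\infty$ and set $v_K(x)=\min_y\{v(y)+K|x-y|\}$. Let $p$ belong to the subdifferential of $v_K$ at $x$. If $v_K(x)=v(x)$, then $p$ belongs to the subdifferential of $v$ at $x$. Otherwise the minimum is attained at some $y\neq x$, and $|p|=K$. So $v_K$ is a Lipschitz Ishii supersolution, and Lemma 4.1 gives $u_{H^*}\le v_K\le v$. **Q.E.D.**

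Thus $\mathbf U^+$ is characterized by a strong comparison result in any geometry, including the cross problem of [BC].

**Remark 4.3.** The same identification holds for (E-evol). Our solutions are Ishii solutions, since smooth test-functions may be taken with separated variables. Conversely, if $u$ is an Ishii subsolution, Steps (a) to (c) of Theorem 3.3 produce Ishii subsolutions of stationary equations, to which Theorem 4.2 applies. The same is true for supersolutions. In the coercive, time-independent case, the stratified solution of [BC], which is $\mathbf U^-$, is therefore our solution for $H^*$.

### 4.2 Two phases separated by a Borel set

Let $H_1\le H_2$ be continuous and satisfy (H$_{\rm BA}$). For a Borel set $E$, let $H_E=H_2$ on $E$ and $H_E=H_1$ elsewhere, and write $u_E$ for the solution.

If $O$ is open, $H_O$ is l.s.c. and $u_O$ is the maximal Ishii subsolution. If $Z$ is compact, $H_Z$ is u.s.c. and $u_Z$ is the minimal Ishii supersolution. The next theorem therefore describes $u_E$ without any reference to Definition 1.1.

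**Theorem 4.4** — *Inner and outer approximation. For every Borel set $E\subset\mathbb R^N$,*
$$\sup\{u_O:\ O\supset E,\ O\text{ open}\}=u_E=\inf\{u_Z:\ Z\subset E,\ Z\text{ compact}\}.$$

This is a statement of capacitability type. It is akin to the question of the width of Borel sets that arises in [ACP], for which a positive answer was announced by Máthé.

*Proof —* By monotonicity, $u_O\le u_E\le u_Z$. Fix $\bar x$, a number $a<\inf_Zu_Z(\bar x)$ and $0<\eta<1$. Let $Q=\overline B(\bar x,R)$ with $\eta R>4M+1$. We look for an open set $O\supset E$ such that $u_O(\bar x)\ge a-2(1+L)\eta$.

**(a)** *The game.* We modify the game of Section 2.1. Now $\mathcal W$ is the set of Ishii subsolutions $w\ge-M$ for $H_1$. They are bounded by $M$ and equi-Lipschitz, and $\mathcal W$ is compact for locally uniform convergence. The nets and the rules refer to the sup norm on $Q$. The constraint on the first move is replaced by $w_1(\bar x)\ge a-\varepsilon_1$, which can be met since $u_\emptyset(\bar x)>a$.

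Call a position of length $n\ge1$ *secured* if some $\hat w\in\mathcal W$ satisfies $|\hat w-w_n|\le\varepsilon_n$ on $Q$ and is an Ishii subsolution for $H_2$ in $B(x_n,4r_n)$. Fix one such $\hat w$ for each secured position.

Player I wins if the play meets a secured position, or if $x_b\notin E$. This condition is Borel.

**(b)** *Player II has no winning strategy.* Assume that $\tau$ is one. The limit points $x_b$ of the plays following $\tau$ form a compact set $Z\subset E$. Let $Z_\rho$ be its open $\rho$-neighborhood.

As $\rho\downarrow0$, the functions $u_{Z_\rho}$ increase. By the classical stability result, their limit is an Ishii supersolution for $H_Z$, so it lies above $u_Z$. Choose $\rho$ such that $\hat w=u_{Z_\rho}$ satisfies $\hat w(\bar x)>a$. This function belongs to $\mathcal W$ and is an Ishii subsolution for $H_2$ in $Z_\rho$.

Let Player I choose each $w_n$ within $\varepsilon_n$ of $\hat w$ on $Q$, which is legal. Since $x_n\to x_b\in Z$, the play is eventually secured, a contradiction.

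**(c)** *Construction of $O$.* Let $\sigma$ be a winning strategy of Player I. The plays following $\sigma$ which are never secured form a compact set, and their limit points lie outside $E$. Let $O$ be the complement of the set of these limit points. It is open and contains $E$.

For a play $b$ following $\sigma$, let $w_b$ be the function $\hat w$ of its first secured position. If there is none, let $w_b\in\mathcal W$ be a cluster point of $(w_n)$.

Suppose that $b$ and $b'$ agree up to $w_n$. If they are secured before round $n$, then $w_b=w_{b'}$. Otherwise both functions are within $4\varepsilon_n$ of $w_n$ on $Q$. So Lemma 2.2 applies, with the frozen operator $\mathbb H_O$ of $H_O$.

Let $y\in Q$, and let $b$ be the play provided by that lemma. If $b$ is secured, then $w_b$ is an Ishii subsolution for $H_2$ near $y$. If not, then $y=x_b\notin O$, and $w_b$ is an Ishii subsolution for $H_1$. In both cases, Lemma 4.1 gives $w_b(y)+\mathbb H_O[w_b](y)\le0$.

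Hence $\tilde u+\mathbb H_O[\tilde u]\le L\eta$ on $Q$. By Lemma 1.2(ii) with $\alpha=\eta$,
$$u_O(\bar x)\ge\tilde u(\bar x)-2L\eta\ge a-5\varepsilon_1-\eta-2L\eta\ge a-2(1+L)\eta.\qquad\textbf{Q.E.D.}$$

## 5. Is Determinacy Really Needed?

For $A\subset\{0,1\}^{\mathbb N}$, consider the game $G(A)$ in which Odd chooses the digits $a_1,a_3,\dots$ and Even chooses $a_2,a_4,\dots$, in turn. Even wins if $a\in A$. The game is *determined* if one of the players has a winning strategy.

In $\mathbb R^2$, let $\mathbb H_0$ be the frozen operator of
$$H_0(p)=\max\big(|p_1|-|p_2|,\ |p|-4\big).$$

**Theorem 5.1** — *Comparison implies determinacy. To each $A$ one can associate a Lebesgue measurable set $E_A\subset\mathbb R^2$, which is Borel if $A$ is Borel, with the following property. If the comparison result holds for*
$$u+\mathbb H_0[u]-\mathbf 1_{E_A}=0,\tag{5.1}$$
*then $G(A)$ is determined.*

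The proof does not use Martin's theorem. It only uses Wolfe's theorem [W], which states that $G(A)$ is determined when $A$ is a $G_\delta$ set.

*Proof —* **(a)** *Strategies as Lipschitz graphs.* Let $\theta=1/16$ and
$$z(a)=\Big(\sum_{n\text{ odd}}a_n\theta^n,\ \sum_{n\text{ even}}a_n\theta^n\Big).$$
The map $z$ is a homeomorphism onto a compact null set $\Gamma=C_1\times C_2\subset[0,\frac18]^2$.

Let two plays follow a strategy $\tau$ of Even and first differ at the odd rank $n$. Their first coordinates differ by at least $\theta^n(1-2\theta^2)/(1-\theta^2)$, and their second coordinates by at most $\theta^{n+1}/(1-\theta^2)$. Hence $\tau$ defines a $\frac18$-Lipschitz map from $C_1$ to $C_2$. We extend it to $g_\tau:\mathbb R\to[0,\frac18]$, affinely on the bounded gaps of $C_1$ and by constants outside.

Let $G_\tau=\{z_2=g_\tau(z_1)\}$. Then $G_\tau\cap\Gamma$ is the image of the plays following $\tau$. In the same way, a strategy $\sigma$ of Odd gives a graph $G_\sigma=\{z_1=g_\sigma(z_2)\}$.

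Both maps are contractions, so $G_\sigma\cap G_\tau$ is a single point. This point is the image of the play of $\sigma$ against $\tau$, and it lies in $\Gamma$.

The set $P=\bigcup_\tau G_\tau$ is closed, since $\tau\mapsto g_\tau$ is continuous from a compact space to the sup norm. We set
$$E_A=z(A)\cup(P\setminus\Gamma).$$
If $\tau$ is winning in $G(A)$, then $G_\tau\subset E_A$. If $\sigma$ is winning, then $G_\sigma\cap E_A=\emptyset$.

**(b)** *Barriers.* Let $w=1-2|z_2-g_\tau(z_1)|$. This function is constant along the vertical translates of $G_\tau$. So any $p$ in its superdifferential satisfies $|p_1|\le|p_2|/8$ and $|p_2|\le2$, with $|p_2|=2$ outside $G_\tau$. Hence $H_0(p)\le0$ on $G_\tau$ and $H_0(p)\le-1$ elsewhere.

It follows that $u_\tau=\max(w,0)$ is an Ishii subsolution for the l.s.c. Hamiltonian $H_0-\mathbf 1_{G_\tau}$. Symmetrically, $v_\sigma=\min(2|z_1-g_\sigma(z_2)|,1)$ is an Ishii supersolution for the u.s.c. Hamiltonian $H_0-\mathbf 1_{\mathbb R^2\setminus G_\sigma}$. By Lemma 4.1, for any set $A$:

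- If $\tau$ is winning in $G(A)$, then $u_\tau$ is a pointwise subsolution of (5.1), and $u_\tau(0)\ge3/4$.
- If $\sigma$ is winning in $G(A)$, then $v_\sigma$ is a pointwise supersolution of (5.1), and $v_\sigma(0)\le1/4$.

**(c)** *Reduction to a $G_\delta$ game.* Assume that comparison holds for (5.1). By Lemma 1.3, $\underline u=\overline u$. So there exists a pointwise subsolution $w$ with $w(0)>1/4$, or a pointwise supersolution $w$ with $w(0)<3/4$.

In either case, let $q=w+\mathbb H_0[w]$. By (1.3), $q$ is an upper limit of continuous functions. The sets $\{q\ge c\}$ are therefore $G_\delta$.

In the first case, $q\le\mathbf 1_{E_A}$. Choose $\gamma>0$ with $w(0)-\gamma>1/4$, and let $A'=\{a:\ q(z(a))\ge\gamma\}$. Then $A'\subset A$ and $q-\gamma\le\mathbf 1_{E_{A'}}$, so $w-\gamma$ is a pointwise subsolution of the equation for $A'$. If Odd had a winning strategy $\sigma$ in $G(A')$, Lemma 1.3 would give $w(0)-\gamma\le v_\sigma(0)\le1/4$, which is false. By Wolfe's theorem, Even has a winning strategy in $G(A')$, hence in $G(A)$.

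In the second case, $q\ge\mathbf 1_{E_A}$. Let $A'=\{a:\ q(z(a))\ge1\}$. Then $A'\supset A$, and $w$ is a pointwise supersolution of the equation for $A'$. A winning strategy $\tau$ of Even in $G(A')$ would give $3/4\le u_\tau(0)\le w(0)$, which is false. So Odd has a winning strategy in $G(A')$, hence in $G(A)$. **Q.E.D.**

**Corollary 5.2.**

*(i) The comparison result fails for some Lebesgue measurable source term.*

*(ii) Theorem 3.1 cannot be proved in Zermelo set theory with the axiom of choice, that is, without the axiom of replacement.*

*Proof —* (i) The axiom of choice provides undetermined games [GS].

(ii) The proof of Theorem 5.1, including Wolfe's theorem, involves only real numbers, sets of real numbers and families of such sets. It can be carried out in Zermelo set theory with choice. By Friedman's theorem [F], the determinacy of all Borel games is not provable in that theory. **Q.E.D.**

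## 6. Further Discussions and Open Problems

**(a)** *Scope.* We assume coercivity in all directions and independence of time. The stratified theory of [BC] needs only normal controllability and allows moving discontinuities, so it is not entirely contained in ours. Hamiltonians which are Borel in both $x$ and $t$ remain to be treated.

**(b)** *The operator is part of the data.* As with flux limiters, the values of $H$ on a null set matter, and so does the way $H$ acts on non-smooth functions. Formula (1.3) is one choice, and Theorems 4.2 and 4.4 support it. Section 3 applies equally to other choices, such as a lower limit in (1.3), and we do not claim that they always give the same solution. We do not identify the operator selected by the vanishing viscosity method, nor do we give a control formula for $\mathbf U^+$.

**(c)** *Smaller spaces of test-functions.* For a given geometry, one would like to know which Lipschitz test-functions are really needed. The proof uses only explicit barriers, the functions $\beta$ of Lemma 2.3 and the glued functions $\tilde u$. For piecewise smooth data, one may hope to replace the last two by piecewise smooth functions.
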